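\documentclass[12pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amsfonts,amsthm,amssymb,bbm,hyperref}

\def\Sp{\operatorname{Sp}}
\def\Pf{\operatorname{Pf}}
\def\dist{\operatorname{dist}}
\def\vol{\operatorname{vol}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cl}[lemma]{Claim}
\newtheorem{cor}[lemma]{Corollary}

\begin{document}

\title{The decay rate of Anderson-localised eigenfunctions on a strip}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For random Schr\"odinger operators on a strip with a regular distribution of the potential, Goldsheid and Sodin proved that the decay rate of every eigenfunction stays below the fastest Lyapunov exponent, and attains the slowest one along a subsequence. We give a short proof of the stronger statement conjectured in their paper: almost surely, the decay rate of every eigenfunction exists and equals the slowest Lyapunov exponent. No regularity is needed; in particular, Bernoulli potentials are allowed. The proof combines the Wronskian identity with Furstenberg's law of large numbers at a single energy.
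\end{abstract}

\section{Introduction}

Fix $W\geq 1$, and consider the operator
\[ (H\psi)(n)=\psi(n+1)+V(n)\psi(n)+\psi(n-1)~,\quad n\geq 0~,\qquad \psi(-1)=0~, \]
on $\ell_2(\mathbb Z_+\to\mathbb C^W)$. The potential is a sequence of independent, identically distributed real symmetric $W\times W$ matrices. As in \cite{GS}, the standing assumptions are that
\begin{equation}\label{eq:moment}
\mathbb E\|V(0)\|^\eta<\infty\quad\text{for some $\eta>0$,}
\end{equation}
and that
\begin{equation}\label{eq:rich}
\left[\begin{aligned}
&\text{the matrices in the support of $V(0)$ have no common non-trivial}\\
&\text{invariant subspace, and two of them differ by a matrix of rank one.}
\end{aligned}\right.
\end{equation}
These cover the Anderson model on $\mathbb Z_+\times\{1,\dots,W\}$ with any non-degenerate single-site distribution having a fractional moment.

Such operators are Anderson-localised: almost surely, they have a basis of exponentially decaying eigenfunctions. For $W=1$ this goes back to Goldsheid, Molchanov and Pastur \cite{GMP} and Kunz and Souillard \cite{KS}, and, for singular distributions, to Carmona, Klein and Martinelli \cite{CKM}. On the strip, regular distributions were treated by Goldsheid \cite{G80} and Lacroix \cite{Lacr}, and singular ones by Klein, Lacroix and Speis \cite{KLS}. Macera and Sodin \cite{MS} handled the general model.

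\medskip
The rate of decay is described by the transfer matrices
\[ T_n(\lambda)=\begin{pmatrix}\lambda-V(n)&-\mathbbm 1\\ \mathbbm 1&0\end{pmatrix}\in\Sp(2W,\mathbb R)~,\qquad
\Phi_{n,m}(\lambda)=T_{n-1}(\lambda)\cdots T_m(\lambda)~,\qquad \Phi_n=\Phi_{n,0}~. \]
By a \emph{solution} at energy $\lambda$ we mean a sequence, not necessarily in $\ell_2$, with $\psi(-1)=0$ and $H\psi=\lambda\psi$. Its boundary data satisfy
\[ \Psi(n)\overset{\text{def}}{=}\binom{\psi(n)}{\psi(n-1)}=\Phi_{n,m}(\lambda)\Psi(m)~. \]
Writing $s_1\geq s_2\geq\cdots$ for the singular values, let $\gamma_j(\lambda)=\lim_{n}\frac1n\mathbb E\log s_j(\Phi_n(\lambda))$ be the Lyapunov exponents. Goldsheid \cite{G95} showed that (\ref{eq:rich}) implies, for every real $\lambda$, that
\begin{equation}\label{eq:zar}
\text{the support of $T_0(\lambda)$ generates a Zariski-dense subgroup of $\Sp(2W,\mathbb R)$.}
\end{equation}
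It follows that $\gamma_1(\lambda)>\cdots>\gamma_W(\lambda)>0$ (Goldsheid and Margulis \cite{GM}), and that the exponents are continuous in $\lambda$ (see \cite{FK,KLS}). The localisation theorem of \cite{KLS,MS}, in the half-line form recorded in \cite[Section~1]{GS}, says that almost surely the spectrum is pure point and all the eigenpairs $(\lambda,\psi)$ obey
\begin{equation}\label{eq:upper}
\limsup_{n\to\infty}\frac1n\log\|\Psi(n)\|\leq-\gamma_W(\lambda)~.
\end{equation}

This paper is about the opposite inequality. A result of Craig and Simon \cite{CS} gives the lower bound $-\gamma_1(\lambda)$, which is sharp for $W=1$. For $W\geq2$, the only improvement known to us is due to Goldsheid and Sodin \cite{GS}. Let $\gamma_*^+(\lambda_0)$ be the infimum of those $\gamma>0$ for which, almost surely, no eigenpair with $\lambda$ in some deterministic neighbourhood of $\lambda_0$ satisfies $\liminf\frac1n\log\|\Psi(n)\|\leq-\gamma$. Define $\gamma_*^-(\lambda_0)\leq\gamma_*^+(\lambda_0)$ in the same way, with $\limsup$ in place of $\liminf$. Theorems~1--3 of \cite{GS} assert that, on the spectrum,
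\begin{equation}\label{eq:gs}
\gamma_*^+\leq\gamma_{*,1}\quad(W\geq3)~,\qquad
\gamma_*^+\leq\frac{2\gamma_1+\gamma_2}{3}\quad(W=2)~,\qquad
\gamma_*^-=\gamma_W\quad(W\geq2)~,
\end{equation}
where $\gamma_{*,1}$ is the root $\gamma$ of
\begin{equation}\label{eq:root}
\gamma+\Big((W-1)\gamma-\sum_{j<W}\gamma_j\Big)_+=\gamma_1~.
\end{equation}
They are proved under a regularity assumption: $V(0)$ has a bounded, compactly supported density on a real-analytic manifold, whose transfer matrices generate $\Sp(2W,\mathbb R)$ as a Lie group. This assumption itself implies (\ref{eq:moment}) and (\ref{eq:zar}). The conjecture that $\gamma_*^+=\gamma_W$ is stated in \cite{GS}, where it is dated to the 1980s or earlier. We prove it, without the regularity assumption.

\begin{thm}\label{thm:1}
Assume (\ref{eq:moment}), and let (\ref{eq:zar}) hold at $\lambda_0$. For every $\gamma>\gamma_W(\lambda_0)$ there is $r>0$ such that, almost surely, all the eigenpairs $(\lambda,\psi)$ of $H$ with $|\lambda-\lambda_0|\leq r$ satisfy
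\[ \liminf_{n\to\infty}\frac1n\log\|\Psi(n)\|\geq-\gamma~. \]
In other words, $\gamma_*^+(\lambda_0)\leq\gamma_W(\lambda_0)$.
\end{thm}

\noindent Together with (\ref{eq:upper}), this determines the rate of decay.

\begin{thm}\label{thm:2}
Assume (\ref{eq:moment}) and (\ref{eq:rich}). Almost surely, all the eigenpairs $(\lambda,\psi)$ of $H$ satisfy
\[ \lim_{n\to\infty}\frac1n\log\big(\|\psi(n)\|+\|\psi(n+1)\|\big)=-\gamma_W(\lambda)~. \]
\end{thm}

\noindent Let $\Sigma$ be the set of energies each neighbourhood of which meets the spectrum $\sigma(H)$ with positive probability. Almost surely, $\sigma(H)\subset\Sigma$.

\begin{cor}\label{cor}
Assume (\ref{eq:moment}) and (\ref{eq:rich}). Then $\gamma_*^-=\gamma_*^+=\gamma_W$ on $\Sigma$. In particular, all of (\ref{eq:gs}) holds there, and $\gamma_*^+<\gamma_1$ if $W\geq2$.
\end{cor}

Here is the idea of the proof. The obstacle is that $\Psi(m)$ depends, through $\lambda$ and $\psi(0)$, on the potential to the right of $m$. We show that this dependence costs only one dimension. Fix a unit vector $\phi\in\ell_2$, and look at all the solutions, at all energies near $\lambda_0$, whose restriction to $[0,m)$ is close to $\phi$. The Wronskian identity forces the directions of their boundary data at $m$ to lie near a single subspace of dimension $W+1$. This subspace is determined by the potential to the left of $m$, so the next $L$ transfer matrices are independent of it, and on average they contract none of its vectors at a rate much above $\gamma_W$. Since $\ell_2$ is separable, countably many choices of $\phi$ account for all the eigenfunctions.

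The tools are classical. Furstenberg's theorem \cite{F} is applied to an exterior power of the symplectic group as in \cite{BL,KLS}. Obtaining uniformity in a parameter by cutting a product into blocks of fixed length is also a familiar device; see e.g.\ Furman \cite{Furman}. The step that we have not seen elsewhere is Claim~\ref{cl:flat}. It allows us to dispense with the large deviation estimates, the density bounds for transfer matrices, the perturbation theory of singular vectors and the two-scale argument of \cite{GS}.

Section~\ref{s:prelim} contains two lemmas, Section~\ref{s:1} the proof of Theorem~\ref{thm:1}, and Section~\ref{s:2} the deduction of Theorem~\ref{thm:2} and Corollary~\ref{cor}.

\medskip
Two remarks are in order. Some irreducibility is necessary: if the strip splits into decoupled chains, each eigenfunction supported on one chain decays at the rate belonging to that chain. Also, our argument is qualitative, and gives no speed of convergence in Theorem~\ref{thm:2}.

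\section{Preliminaries}\label{s:prelim}

Let $J=\left(\begin{smallmatrix}0&-\mathbbm 1\\ \mathbbm 1&0\end{smallmatrix}\right)$, and let $\omega(x,y)=\langle Jx,y\rangle$ be the symplectic form on $\mathbb R^{2W}$. A subspace is isotropic if $\omega$ vanishes on it. Every isotropic subspace lies in a Lagrangian one, i.e.\ in an isotropic subspace of dimension $W$. Let $S$ be the unit sphere of $\mathbb R^{2W}$, and set
\[ \mathcal C=\{F\subset\mathbb R^{2W}\,:\,\text{$F$ is a $(W+1)$-dimensional subspace containing a Lagrangian one}\}~, \]
\[ U_r(F)=\{w\in S\,:\,\dist(w,S\cap F)<r\}~. \]
We fix $\lambda_0$ as in Theorem~\ref{thm:1} and put $\xi_n=\log(2+|\lambda_0|+\|V(n)\|)$. By (\ref{eq:moment}), $\mathbb E\xi_n^2<\infty$. Both $T_n(\lambda)$ and its inverse have norm at most $e^{\xi_n}$ when $|\lambda-\lambda_0|\leq1$, so
\begin{equation}\label{eq:apriori}
\big|\log\|\Phi_{n,m}(\lambda)w\|\big|\leq\xi_m+\cdots+\xi_{n-1}\qquad(w\in S~,\ |\lambda-\lambda_0|\leq1)~.
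\end{equation}

\paragraph{Contraction over one block}
The only result on random matrix products used to prove Theorem~\ref{thm:1} is the following form of Furstenberg's law of large numbers \cite{F}; see \cite[Part~A, Corollary~III.3.4]{BL}. Let $g_1,g_2,\dots$ be independent, identically distributed invertible operators on a Euclidean space, with $\mathbb E\log^+\|g_1^{\pm1}\|<\infty$. Suppose that the support of $g_1$ is strongly irreducible, i.e.\ preserves no finite union of non-zero proper subspaces. Then
\begin{equation}\label{eq:furst}
\lim_{n\to\infty}\frac1n\mathbb E\log\|g_n\cdots g_1e\|=\lim_{n\to\infty}\frac1n\mathbb E\log\|g_n\cdots g_1\|\quad\text{uniformly over unit vectors $e$.}
\end{equation}

\begin{lemma}\label{l:block}
For every $\gamma>\gamma_W(\lambda_0)$ there are $L\geq1$ and $r\in(0,1]$ such that, for all $F\in\mathcal C$,
\[ \mathbb E\,\inf\big\{\log\|\Phi_L(\lambda)w\|\,:\,|\lambda-\lambda_0|\leq r~,\ w\in U_r(F)\big\}\geq-\gamma L~. \]
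\end{lemma}

\begin{proof}
For $g\in\Sp(2W,\mathbb R)$, let $\vol(g|_F)$ be the factor by which $g$ multiplies volumes in $F$. The subspace $E=JF^\perp$ has dimension $W-1$. It is isotropic, since it lies in any Lagrangian subspace of $F$. Jacobi's identity for complementary minors and the relations $\det g=1$, $(g^*)^{-1}=JgJ^{-1}$ give
\[ \vol(g|_F)=\vol\big((g^*)^{-1}|_{F^\perp}\big)=\vol(g|_E)=\|g^{\wedge(W-1)}e\|~, \]
where $e$ is the wedge product of an orthonormal basis of $E$. Completing $w\in S\cap F$ to an orthonormal basis of $F$, we also have $\vol(g|_F)\leq\|gw\|\,s_1(g)\cdots s_W(g)$. Hence
\begin{equation}\label{eq:vol}
\min_{w\in S\cap F}\|gw\|\geq\frac{\|g^{\wedge(W-1)}e\|}{s_1(g)\cdots s_W(g)}~.
\end{equation}

The vectors $e$ coming from isotropic $(W-1)$-dimensional subspaces span a standard irreducible representation $\mathcal V$ of $\Sp(2W,\mathbb R)$: the $(W-1)$-th fundamental one, or the trivial one if $W=1$. The symplectic group is connected, so by (\ref{eq:zar}) the support of $T_0(\lambda_0)$ is strongly irreducible on $\mathcal V$. The norm of $g^{\wedge(W-1)}$ on $\mathcal V$ is $s_1(g)\cdots s_{W-1}(g)$, because the top $W-1$ singular vectors of $g$ can be chosen to span an isotropic subspace. Therefore (\ref{eq:furst}) and (\ref{eq:vol}) yield
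\[ \liminf_{L\to\infty}\,\inf_{F\in\mathcal C}\frac1L\,\mathbb E\min_{w\in S\cap F}\log\|\Phi_L(\lambda_0)w\|\geq\sum_{j=1}^{W-1}\gamma_j(\lambda_0)-\sum_{j=1}^{W}\gamma_j(\lambda_0)=-\gamma_W(\lambda_0)~. \]
Fix $L$ for which the infimum over $F$ is strictly greater than $-\gamma$. Passing to the infimum in the statement lowers the quantity under the expectation by at most
\[ \Delta_r=\max\Big\{\big|\log\|\Phi_L(\lambda)w\|-\log\|\Phi_L(\lambda_0)w'\|\big|\,:\,|\lambda-\lambda_0|\leq r~,\ w,w'\in S~,\ \|w-w'\|\leq r\Big\}~, \]
which does not depend on $F$. By uniform continuity, $\Delta_r\to0$ as $r\to0$. By (\ref{eq:apriori}) and dominated convergence, $\mathbb E\Delta_r\to0$, so any sufficiently small $r$ will do.
\end{proof}

\paragraph{A geometric lemma}
For $w_1,\dots,w_4\in\mathbb R^{2W}$, write $\omega_{ab}=\omega(w_a,w_b)$ and consider the Pfaffian
\[ \Pf(w_1,w_2,w_3,w_4)=\omega_{12}\omega_{34}-\omega_{13}\omega_{24}+\omega_{14}\omega_{23}~, \]
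which is linear in each argument. Call a set $K\subset S$ \emph{$\epsilon$-flat} if $|\Pf|\leq\epsilon$ on $K^4$.

\begin{lemma}\label{l:geom}
For every $r>0$ there are $\epsilon>0$ and $F_1,\dots,F_p\in\mathcal C$ such that each $\epsilon$-flat set is contained in one of $U_r(F_1),\dots,U_r(F_p)$.
\end{lemma}

\begin{proof}
First we show that a $0$-flat set $K$ lies in some $F\in\mathcal C$. By linearity, $\Pf$ vanishes on $G=\operatorname{span}K$. If $G$ is isotropic, there is nothing to prove. Otherwise choose $w_1,w_2\in G$ with $\omega_{12}\neq0$, and let $G_0=\{w\in G:\omega(w_1,w)=0\}$. For $w_3,w_4\in G_0$ we get $0=\Pf=\omega_{12}\omega_{34}$, so $G_0$ is isotropic. Extend $G_0$ to a Lagrangian subspace and add $w_2$. The resulting subspace contains $G$, and belongs to $\mathcal C$ since $\omega_{12}\neq0$ and $w_1\in G_0$.

Next, for small $\epsilon$, every $\epsilon$-flat set lies in $U_{r/2}(F)$ for some $F\in\mathcal C$. If not, take counterexamples with $\epsilon\to0$. A subsequence of their closures converges in the Hausdorff metric. The limit is $0$-flat, so it lies in some $F\in\mathcal C$, and the counterexamples eventually lie in $U_{r/2}(F)$, a contradiction.

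Finally, let $F_1,\dots,F_p$ be an $r/2$-net in $\mathcal C$ for the Hausdorff distance between the spheres $S\cap F$.
\end{proof}

\section{Proof of Theorem~\ref{thm:1}}\label{s:1}

Given $\gamma>\gamma_W(\lambda_0)$, take $L$ and $r$ from Lemma~\ref{l:block}, and then $\epsilon\leq1$ and $F_1,\dots,F_p$ from Lemma~\ref{l:geom}. Set $\delta=\epsilon/54$.

Fix a deterministic unit vector $\phi\in\ell_2(\mathbb Z_+\to\mathbb R^W)$. For $m\geq1$, let
\[ K_m=\left\{\frac{\Psi(m)}{\|\Psi(m)\|}\,:\,\text{$\psi$ is a real solution at an energy $\lambda$,}\ \ |\lambda-\lambda_0|\leq r~,\ \ \|\mathbbm 1_{[0,m)}\psi-\phi\|_{\ell_2}\leq\delta\right\}~. \]
The solutions in this definition are non-zero, so $\Psi(m)\neq0$. The set $K_m$, which may be empty, depends only on $V(0),\dots,V(m-1)$.

\begin{cl}\label{cl:flat}
For every potential and every $m$, the set $K_m$ is $\epsilon$-flat.
\end{cl}

\begin{proof}
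Take four solutions $\psi_a$ as in the definition of $K_m$, at energies $\lambda_a$. Since $V(n)$ is symmetric, the eigenvalue equation gives
\[ \omega\big(\Psi_a(n+1),\Psi_b(n+1)\big)-\omega\big(\Psi_a(n),\Psi_b(n)\big)=(\lambda_a-\lambda_b)\langle\psi_a(n),\psi_b(n)\rangle~. \]
The boundary condition gives $\omega(\Psi_a(0),\Psi_b(0))=0$. Summing over $n<m$, we obtain the Wronskian identity for the unit vectors $w_a=\Psi_a(m)/\|\Psi_a(m)\|$:
\[ \omega_{ab}=c_{ab}d_{ab}~,\qquad c_{ab}=\sum_{n<m}\langle\psi_a(n),\psi_b(n)\rangle~,\qquad d_{ab}=\frac{\lambda_a-\lambda_b}{\|\Psi_a(m)\|\,\|\Psi_b(m)\|}~. \]
The truncated solutions are $\delta$-close to the unit vector $\phi$, so $|c_{ab}-1|\leq3\delta\leq\frac12$. As $|\omega_{ab}|\leq1$, it follows that
\begin{equation}\label{eq:close}
|d_{ab}|\leq2~,\qquad|\omega_{ab}-d_{ab}|\leq6\delta~.
\end{equation}
Now divide the elementary identity
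\[ (\lambda_1-\lambda_2)(\lambda_3-\lambda_4)-(\lambda_1-\lambda_3)(\lambda_2-\lambda_4)+(\lambda_1-\lambda_4)(\lambda_2-\lambda_3)=0 \]
by $\prod_a\|\Psi_a(m)\|$, to get $d_{12}d_{34}-d_{13}d_{24}+d_{14}d_{23}=0$. By (\ref{eq:close}), replacing $d$ with $\omega$ changes each of the three products by at most $18\delta$. Thus $|\Pf(w_1,w_2,w_3,w_4)|\leq54\delta=\epsilon$.
\end{proof}

By the claim and Lemma~\ref{l:geom}, for each $k\geq1$ there is a least index $j_k$ such that $K_{kL}\subset U_r(F_{j_k})$. This index is measurable with respect to the $\sigma$-algebra $\mathcal F_k$ generated by $V(n)$, $n<kL$. Indeed, $K_m\not\subset U_r(F_j)$ is a closed condition on $V(0),\dots,V(m-1)$, because the data $(\lambda,\psi(0))$ of a solution witnessing it range over a compact set. Let
\[ X_k=\inf\big\{\log\|\Phi_{(k+1)L,kL}(\lambda)w\|\,:\,|\lambda-\lambda_0|\leq r~,\ w\in U_r(F_{j_k})\big\}~. \]

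\begin{cl}\label{cl:lln}
Almost surely, $\displaystyle\liminf_{N\to\infty}\frac1N\sum_{k=1}^NX_k\geq-\gamma L$.
\end{cl}

\begin{proof}
The matrix function $\Phi_{(k+1)L,kL}(\cdot)$ is independent of $\mathcal F_k$ and distributed as $\Phi_L(\cdot)$. Hence $\mathbb E[X_k\,|\,\mathcal F_k]\geq-\gamma L$ by Lemma~\ref{l:block}. The variable $X_k$ is $\mathcal F_{k+1}$-measurable, and $\sup_k\mathbb EX_k^2<\infty$ by (\ref{eq:apriori}). Thus $X_k-\mathbb E[X_k\,|\,\mathcal F_k]$ are martingale differences with bounded variances, and their averages tend to zero almost surely.
\end{proof}

Let $\phi$ run over a countable dense subset of the unit sphere of $\ell_2(\mathbb Z_+\to\mathbb R^W)$. We work on the event of full probability on which Claim~\ref{cl:lln} holds for all these $\phi$, and $\xi_n/n\to0$.

Let $(\lambda,\psi)$ be an eigenpair with $|\lambda-\lambda_0|\leq r$. Passing to the real or imaginary part and rescaling, we may assume that $\psi$ is real and $\|\psi\|_{\ell_2}=1$. Choose $\phi$ from the countable set so that $\|\psi-\phi\|_{\ell_2}<\delta$. For all large $k$ we have $\|\mathbbm 1_{[0,kL)}\psi-\phi\|_{\ell_2}\leq\delta$. The direction of $\Psi(kL)$ then lies in $K_{kL}\subset U_r(F_{j_k})$, and therefore
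\[ \log\|\Psi((k+1)L)\|\geq\log\|\Psi(kL)\|+X_k~. \]
Summing over $k$ and applying Claim~\ref{cl:lln}, we find that
\[ \liminf_{N\to\infty}\frac1{NL}\log\|\Psi(NL)\|\geq-\gamma~. \]
By (\ref{eq:apriori}), $\log\|\Psi(n)\|$ varies by $o(N)$ over $NL\leq n\leq(N+1)L$, so the same bound holds along all integers. \qed

\section{Proof of Theorem~\ref{thm:2} and Corollary~\ref{cor}}\label{s:2}

Under (\ref{eq:rich}), Theorem~\ref{thm:1} applies at every $\lambda_0$. Fix $q\in\mathbb N$, and use it with $\gamma=\gamma_W(\lambda_0)+1/q$. As $\gamma_W$ is continuous, $\lambda_0$ has an open neighbourhood in which, almost surely, all the eigenpairs satisfy
\[ \liminf_{n\to\infty}\frac1n\log\|\Psi(n)\|\geq-\gamma_W(\lambda)-\frac2q~. \]
Cover $\mathbb R$ by countably many such neighbourhoods, let $q\to\infty$, and combine the result with (\ref{eq:upper}). Since $\|\psi(n)\|+\|\psi(n+1)\|$ is within a factor of $\sqrt2$ of $\|\Psi(n+1)\|$, this proves Theorem~\ref{thm:2}.

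Now let $\lambda_0\in\Sigma$. Theorem~\ref{thm:1} gives $\gamma_*^-(\lambda_0)\leq\gamma_*^+(\lambda_0)\leq\gamma_W(\lambda_0)$. The spectrum is pure point, so every neighbourhood of $\lambda_0$ contains an eigenvalue with positive probability. Hence (\ref{eq:upper}) and the continuity of $\gamma_W$ give $\gamma_*^-(\lambda_0)\geq\gamma_W(\lambda_0)$, and the three quantities are equal.

It remains to compare with (\ref{eq:gs}). The left-hand side of (\ref{eq:root}) is strictly increasing in $\gamma$, and at $\gamma=\gamma_W$ it equals $\gamma_W\leq\gamma_1$. Thus $\gamma_W\leq\gamma_{*,1}$. For $W=2$ we have $\gamma_2\leq(2\gamma_1+\gamma_2)/3$. Finally, $\gamma_W<\gamma_1$ for $W\geq2$ by \cite{GM}. \qed

\begin{thebibliography}{99}

\bibitem{BL} P.~Bougerol, J.~Lacroix, \emph{Products of Random Matrices with Applications to Schr\"odinger Operators}, Birkh\"auser, Boston, 1985.

\bibitem{CKM} R.~Carmona, A.~Klein, F.~Martinelli, Anderson localization for Bernoulli and other singular potentials, Comm.\ Math.\ Phys.\ 108 (1987), 41--66.

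\bibitem{CS} W.~Craig, B.~Simon, Subharmonicity of the Lyaponov index, Duke Math.\ J.\ 50 (1983), 551--560.

\bibitem{Furman} A.~Furman, On the multiplicative ergodic theorem for uniquely ergodic systems, Ann.\ Inst.\ H.~Poincar\'e Probab.\ Statist.\ 33 (1997), 797--815.

\bibitem{F} H.~Furstenberg, Noncommuting random products, Trans.\ Amer.\ Math.\ Soc.\ 108 (1963), 377--428.

\bibitem{FK} H.~Furstenberg, Y.~Kifer, Random matrix products and measures on projective spaces, Israel J.\ Math.\ 46 (1983), 12--32.

\bibitem{G80} I.~Goldsheid, Structure of the spectrum of the Schr\"odinger random difference operator, Dokl.\ Akad.\ Nauk SSSR 255 (1980), 273--277.

\bibitem{G95} I.~Goldsheid, Zariski closure of subgroups of the symplectic group and Lyapunov exponents of the Schr\"odinger operator on the strip, Comm.\ Math.\ Phys.\ 174 (1995), 347--365.

\bibitem{GM} I.~Goldsheid, G.~Margulis, Lyapunov indices of a product of random matrices, Russian Math.\ Surveys 44:5 (1989), 11--71.

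\bibitem{GMP} I.~Goldsheid, S.~Molchanov, L.~Pastur, A pure point spectrum of the stochastic one-dimensional Schr\"odinger operator, Funct.\ Anal.\ Appl.\ 11 (1977), 1--8.

\bibitem{GS} I.~Goldsheid, S.~Sodin, Lower bounds on Anderson-localised eigenfunctions on a strip, Comm.\ Math.\ Phys.\ 392 (2022), 125--144; arXiv:2012.03017.

\bibitem{KLS} A.~Klein, J.~Lacroix, A.~Speis, Localization for the Anderson model on a strip with singular potentials, J.\ Funct.\ Anal.\ 88 (1990), 135--155.

\bibitem{KS} H.~Kunz, B.~Souillard, Sur le spectre des op\'erateurs aux diff\'erences finies al\'eatoires, Comm.\ Math.\ Phys.\ 78 (1980), 201--246.

\bibitem{Lacr} J.~Lacroix, Localisation pour l'op\'erateur de Schr\"odinger al\'eatoire dans un ruban, Ann.\ Inst.\ H.~Poincar\'e Phys.\ Th\'eor.\ 40 (1984), 97--116.

\bibitem{MS} D.~Macera, S.~Sodin, Anderson localisation for quasi-one-dimensional random operators, Ann.\ Henri Poincar\'e 23 (2022), 4227--4247; arXiv:2110.00097.

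\end{thebibliography}

\end{document}
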